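# Powers of the circular β-ensemble: Gaussian limits, imaginary chaos, and a transition at β = 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duits and Johansson proved that traces of arbitrary $n$-dependent powers of a Haar unitary matrix are asymptotically independent Gaussians. We determine the joint limit law of such traces in the circular β-ensemble, for every $\beta>0$ and all sequences of powers. The Gaussian theorem holds exactly when $\beta\le4$. For $\beta>4m^2$, the powers near $mn$ converge instead to Fourier coefficients of imaginary Gaussian multiplicative chaos, with an explicit amplitude. We find the order of the variance at every frequency. For $\beta<4$ we also prove a central limit theorem for general $n$-dependent test functions.

## 1. Introduction

The circular β-ensemble is the law of $n$ angles with density proportional to $\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^\beta$. Put
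$$X(f)=\sum_i f(\theta_i),\quad p_k=X(e^{ik\theta}),\quad V_n(k)=E|p_k|^2,\quad a=\frac2\beta,\quad \gamma_m=\frac{4m^2}{\beta}.$$
For $\beta=2$, $p_k=\operatorname{Tr}U^k$ with $U$ Haar unitary. Rotation invariance gives $Ep_kp_l=0$ for $k,l\ge1$, and $Ep_k\bar p_l=0$ for $k\ne l$. Integrals and norms on the circle use $d\theta/2\pi$. Implicit constants depend on β and on parameters declared fixed.

### Previous results

For $\beta=2$, Gaussian limits are due to Diaconis and Shahshahani [DS] for fixed $k$, to Rains [R] for one $k\ge n$, and to Duits and Johansson [DJ] jointly for arbitrary $k(n)$. The last paper ends by asking when $X(f_n)$ is asymptotically Gaussian for general $f_n$. It is for smooth mesoscopic test functions [S], and in general it is not for microscopic ones [HR].

For general β, the known limit laws concern frequencies $k=o(n)$ [J, JM, La, Li]. At higher frequencies, fourth moments were computed for $\beta=1,2,4$ in [HSW]. For other β, I know of no limit law for $p_k$ with $k\ge cn$.

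The pair correlation is better understood. Haldane's theory [H] predicts oscillating terms with decay exponents $\gamma_m$, which Forrester established for even β [F]. For general β, after the bounds of [QV, DM], Assiotis [A] obtained the leading term for the limiting process $\mathrm{Sine}_\beta$. Peaks of $V_n$ for $\beta\ge4$ are seen numerically in [W].

### New results

Let $\xi_1,\xi_2,\dots$ be independent standard complex Gaussians, and let ω be independent of them and uniform on the unit circle. Set
$$h(z)=2\operatorname{Im}\sum_{l\ge1}\sqrt{a/l}\,\xi_lz^l,\qquad Eh(z)h(w)=-2a\log|1-z\bar w|.$$
For $m\ge1$ with $\gamma_m<1$, the limit
$$\mu_m(q)=\lim_{r\uparrow1}(1-r^2)^{-am^2}\int e^{-iq\theta}e^{imh(re^{i\theta})}$$
exists in $L^2$. These are the Fourier coefficients of imaginary multiplicative chaos [JSW]. Their second moments are
$$c_m(q)=\int e^{-iq\theta}|1-e^{i\theta}|^{-\gamma_m}\asymp(1+|q|)^{\gamma_m-1}.$$
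Define
$$\kappa_m=\prod_{l=1}^m\frac{\Gamma(1+al)}{\Gamma(1-a(l-1))}.$$

Call a sequence of positive integers $k=k(n)$

- *fixed* if it is constant;
- *resonant* if $k=mn+q$ with constant integers $m\ge1$ and $q$, where $\gamma_m<1$;
- *generic* if $k\to\infty$ and $|k-mn|\to\infty$ for every $m\ge1$ with $\gamma_m<1$.

Every sequence has a subsequence of one of these types. Resonant sequences exist only for $\beta>4$.

**Theorem 1.** Let $\beta>0$. Take finitely many sequences of these types, with distinct values for each $n$. Then, jointly in law,
$$\frac{p_k}{\sqrt{V_n(k)}}\to\xi_k\ \ \text{(fixed)},\qquad \frac{p_{mn+q}}{n^{1-2m^2/\beta}}\to\kappa_m\,\omega^m\mu_m(q)\ \ \text{(resonant)},$$
while the generic $p_k/\sqrt{V_n(k)}$ converge to standard complex Gaussians, independent of each other and of $(h,\omega)$. No resonant limit is Gaussian.

Thus normalised traces of arbitrary distinct powers always converge to independent complex Gaussians if and only if $\beta\le4$.

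The resonant limit is a rigorous form of Haldane's prediction that the $m$-th harmonic of the particle density is the field $e^{imh}$. The value $\kappa_1^2=\Gamma(1+2/\beta)^2$ agrees with the amplitude in [A].

**Theorem 2.** For large $n$, uniformly in $k\ge1$,
$$V_n(k)\asymp v_n(k):=\min(k,n)+\sum_{m\ge1:\ \gamma_m\le1}n^{2-\gamma_m}\sum_{|k-mn|<j\le n}j^{\gamma_m-2}.$$
Moreover:

1. If $k/n\to x\in(0,\infty)$ and $x$ is not an integer $m$ with $\gamma_m\le1$, then $V_n(k)/n$ has a finite positive limit depending only on β and $x$.
2. If $k/n\to\infty$, then $V_n(k)\sim n$.
3. If $m\ge1$, $\gamma_m<1$ and $q=o(n)$, then $V_n(mn+q)\sim\kappa_m^2c_m(q)n^{2-\gamma_m}$.

In particular, at each threshold $\beta=4m^2$ the trace $p_{mn}$ is asymptotically Gaussian with variance of order $n\log n$.

**Theorem 3.** Let $\beta<4$. Let $f_n$ be real, continuous and of mean zero, with
$$\sup_n\sum_{k\ge1}\min(k,n)|\hat f_n(k)|^2<\infty,\qquad \sup_{|\theta-\theta'|\le1/n}|f_n(\theta)-f_n(\theta')|\to0 .$$
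Then
$$Ee^{iX(f_n)}-\exp\Big(-\sum_{k\ge1}V_n(k)|\hat f_n(k)|^2\Big)\to0 .$$

For $\beta=2$ this is a strong Szegő theorem for general $n$-dependent symbols, and it gives a sufficient condition of the kind asked for in [DJ]. The second hypothesis cannot be dropped [HR]. For $\beta>4$ the theorem fails for a multiple of $n^{a-1}\cos n\theta$, by Theorem 1. I do not decide whether Theorem 3 holds at $\beta=4$.

### Method and quoted tools

We expand $p_k$ orthogonally over lattice paths of area $k$. The squared norms of the terms are governed by a birth-and-death chain. Related deterministic expansions appear in [GZ]. The same chain describes the phase moments of $\mathrm{Sine}_\beta$ in Li, Qu, Valkó and Virág [LQVV], and the first identity in (4) is a finite-$n$ analogue of their pair correlation formula. The analogue of Proposition 7 for real chaos is due to Chhaibi and Najnudel [CN]. For $k\gg n$ we use loop equations and Stein's method.

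We use the Killip–Nenciu model, stated in Section 2, and three other known facts.

**Fact A** ([M, VI.10], [JM]). If $F=\sum_{1\le k\le o(n)}t_kp_k$ with $\sum k|t_k|^2$ bounded, then each moment $EF^r\bar F^s$ changes by $o(1)$ when the $p_k$ are replaced by $\sqrt{ak}\,\xi_k$.

Indeed, the Jack polynomials are orthogonal for both laws. The ratio of their squared norms is $\prod_{(i,j)\in\lambda}\frac{n+(j-1)a-i+1}{n+ja-i}$, which is $1+o(1)$ for $|\lambda|=o(n)$.

**Fact B** (Nualart–Peccati, Peccati–Tudor; [NP, Theorems 5.2.7 and 6.2.3]). Let $g_j$ be independent standard complex Gaussians. Consider finitely many forms $\sum F_n(j_1,\dots,j_r)g^*_{j_1}\cdots g^*_{j_r}$ over distinct indices. Each has a fixed degree and a fixed pattern $*$ of conjugations, and $\|F_n\|_{\ell^2}$ is bounded. Suppose every splitting of the indices into two nonempty groups makes $F_n$ a matrix of operator norm $o(1)$. Then the forms are asymptotically jointly Gaussian.

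This version follows because the contractions in the cited theorems have the form $TT^{\mathsf T}$, and $\|TT^{\mathsf T}\|_{HS}\le\|T\|_{op}\|T\|_{HS}$.

**Fact C** ([KS]). The point process $\{n\theta_i\}$, with $\theta_i\in[-\pi,\pi)$, converges in law to a simple point process.

## 2. An orthogonal expansion

Let ω be uniform on the circle. Independently, let $\alpha_1,\alpha_2,\dots$ be independent points of the unit disc, where $\alpha_j$ has density $\frac s\pi(1-|\alpha|^2)^{s-1}$ with $s=j/a$. Put
$$\varphi_\alpha(w)=\frac{\alpha+w}{1+\bar\alpha w},\qquad B_1(z)=\omega z,\qquad B_{j+1}(z)=z\varphi_{\alpha_j}(B_j(z)).$$
The theorem of Killip and Nenciu [KN], written through the Schur algorithm, states that
$$\frac1{1-B_n(z)}=\sum_{i=1}^n\frac{\lambda_i}{1-ze^{i\theta_i}},\tag{1}$$
where $(\theta_i)$ is the circular β-ensemble and $(\lambda_i)$ is an independent Dirichlet$(\beta/2,\dots,\beta/2)$ vector.

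By induction, $(1-B_n)\prod_{j<n}(1+\bar\alpha_jB_j)$ is a polynomial of degree at most $n$ with constant term 1. By (1) it equals $\prod_i(1-ze^{i\theta_i})$. Hence
$$\sum_{k\ge1}\frac{p_k}kz^k=L_n+\sum_{m\ge1}\frac{B_n^m}m,\qquad L_n=-\sum_{j<n}\log(1+\bar\alpha_jB_j).\tag{2}$$

Write $\varphi_\alpha(w)^m=\sum_lu_{m,l}(\alpha)w^l$. A *path* is a sequence $\pi=(m_n,\dots,m_1)$ of nonnegative integers whose support is a nonempty interval. Its *area* is $A=\sum m_j$. If $t$ is the largest index in the support, set
$$Y_\pi=\frac{\omega^{m_1}}{m_t}\prod_{j<t}u_{m_{j+1},m_j}(\alpha_j)\times\begin{cases}1,&t=n,\\(-\bar\alpha_t)^{m_t},&t<n.\end{cases}$$
Iterating $B_{j+1}^m=z^m\sum_lu_{m,l}(\alpha_j)B_j^l$ in (2) gives
$$p_k=k\sum_{A(\pi)=k}Y_\pi.\tag{3}$$
Rotating $\alpha_j$ by $e^{ix}$ multiplies $Y_\pi$ by $e^{i(m_{j+1}-m_j)x}$. Rotating ω multiplies it by $e^{im_1x}$. These characters determine π, so **the $Y_\pi$ are orthogonal**. Call $k^2E|Y_\pi|^2$ the *weight* of a path of area $k$. The weights sum to $V_n(k)$.

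By Parseval, $Q_j(m,l)=E|u_{m,l}(\alpha_j)|^2$ is a Markov kernel, absorbed at 0. Start a chain at $m_n=m$ and draw $m_j$ from $Q_j(m_{j+1},\cdot)$. Let $P_n(m,k)$ be the probability that its area is $k$. The paths with $m_n=m\ge1$ have total weight $(k/m)^2P_n(m,k)$.

By (1), $\sum_i\lambda_ie^{ik\theta_i}=\sum_{A(\pi)=k}m_nY_\pi$. Take the inner product of this identity with $p_k$, and with itself. Since $E\lambda_i=1/n$ and $E\lambda_i\lambda_j=(1+a\delta_{ij})/(n(n+a))$, we obtain
$$\sum_{m\ge1}\frac kmP_n(m,k)=\frac{V_n(k)}n,\qquad\sum_{m\ge1}P_n(m,k)=\frac{V_n(k)/n+a}{n+a}.\tag{4}$$
In particular, for $M\ge1$,
$$\text{the paths with }m_n\ge M\text{ have weight at most }\frac{k}{Mn}V_n(k).\tag{5}$$

Let $S(t)$ be the continuous-time walk on $\mathbb Z_{\ge0}$ with generator
$$\mathcal Gf(m)=m^2\big(f(m+1)-2f(m)+f(m-1)\big).$$
It is a time change of simple random walk, so it is absorbed at 0 after finitely many jumps.

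**Lemma 1.** We have $Q_j(m,l)=P_m(S(\tau_j)=l)$, where
$$\tau_j=\sum_{i\ge0}\frac{e_i}{(s+i)(s+i+1)},\qquad s=j/a,$$
and the $e_i$ are independent standard exponentials, independent of $S$.

*Proof.* The argument is a form of Berezin's product formula [B]. Put $y=1-|\alpha|^2$. For $|w|=|w'|=1$, the function $F=\varphi_\alpha(w)\overline{\varphi_\alpha(w')}$ has modulus one. Its argument is harmonic in α, and
$$y|\partial\arg F|=y\Big|\frac1{w+\alpha}-\frac1{w'+\alpha}\Big|=|F-1|.$$
So $y^2\partial\bar\partial F^m=m^2(F^{m+1}-2F^m+F^{m-1})$. Extracting the coefficient of $w^l\bar w'^l$ gives $y^2\partial\bar\partial|u_{m,l}|^2=\mathcal G|u_{m,l}|^2$, with $\mathcal G$ acting on $m$.

Integrate against $\frac s\pi y^{s-1}$ and use
$$\partial\bar\partial y^{s+1}=s(s+1)y^{s-1}-(s+1)^2y^s.$$
The boundary terms vanish because $|\nabla F^m|\lesssim m/y$. Writing $Q^{(s)}$ for the kernel with parameter $s$, we get
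$$\mathcal GQ^{(s)}=s(s+1)\big(Q^{(s)}-Q^{(s+1)}\big).$$
Since $S$ does not explode, this resolvent equation gives
$$Q^{(s)}(m,l)=E_mQ^{(s+1)}\Big(S\big(\tfrac{e_0}{s(s+1)}\big),l\Big).$$
Iterate, and use that $Q^{(s)}$ tends entrywise to the identity as $s\to\infty$. ∎

So the chain is $S$ sampled after independent waiting times $\tau_{n-1},\tau_{n-2},\dots$. We have $E\tau_j=a/j$, $\operatorname{Var}\tau_j\lesssim j^{-3}$, and $\|\tau_j\|_r\lesssim1/j$ for fixed $r$. Hence, uniformly in $l\ge1$,
$$Q_j(l,l)=1-\frac{\gamma_l}j+O\Big(\frac{l^4}{j^2}\Big),\qquad Q_j(l,l\pm1)=\frac{al^2}j+O\Big(\frac{l^4}{j^2}\Big),\tag{6}$$
and these entries are positive.

Put $H_j(m,l)=Q_j(m,l)/m^2$ for $m\ge1$, and $H_j(0,l)=E|\alpha_j|^{2l}/l^2$ for $l\ge1$.

**Lemma 2.** There is $\nu_0\in(1,2)$ such that the chain started at $m_n=l$ satisfies $\|A\|_{\nu_0}\lesssim ln$. Also, for fixed $m\ge0$,
$$H_j(m,l)\lesssim j^{-|l-m|}\quad(|l-m|=1,2),\qquad\sum_{|l-m|\ge3}(1+l^{\nu_0})H_j(m,l)\lesssim j^{-3}.$$

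*Proof.* The binomial series gives $\mathcal Gm^{\nu_0}\le c\,m^{\nu_0}$ with $c=2^{\nu_0}-2$. Thus $E_lS(t)^{\nu_0}\le l^{\nu_0}e^{ct}$. For $\nu_0$ close to 1 we have $Ee^{2c\tau_j}\le e^{4ca/j}$, and so $\|m_j\|_{\nu_0}\lesssim l(n/j)^{1/2}$. Sum over $j$.

For $m\ge1$, reaching $l$ requires $|l-m|$ jumps of $S$. This gives the first bound on $H_j$. The strong Markov property at the third jump bounds the sum by $CE[\tau_j^3e^{c\tau_j}]\lesssim j^{-3}$.

For $m=0$ the first bound is immediate. The sum is at most $CE[|\alpha_j|^6(1-|\alpha_j|^2)^{1-\nu_0}]\lesssim j^{-3}$, provided $\nu_0<1+\beta/2$. ∎

## 3. Weights of paths

A path *jumps at $j$* if $m_j\ne m_{j+1}$. Its *first jump* is the largest such $j$, and its *scale* is the power of two $J$ with $J\le j<2J$. Constant paths have scale 1. A path of scale $J$ is *$R$-regular* if $m_1=0$ and it has at most $R$ jumps, all of size one and all at indices at least $J/R$.

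Fix $\nu\in(1,\nu_0)$ and $m\ge0$. For $k=mn+q\ge1$, define
$$y_J=\min(1,J/|q|),\qquad b_J=k^2(J/n)^{\gamma_m}J^{-1}y_J^{\nu}.$$

**Lemma 3.** The paths of area $k$ and scale $J$ with $m_n=m$ have weight $O(b_J)$. Those that are not $R$-regular have weight at most $\varepsilon(R,J)b_J$, where ε does not depend on $n,k$ and
$$\lim_{R\to\infty}\limsup_{J\to\infty}\varepsilon(R,J)=0.$$

*Proof.* A constant path requires $q=0$, and has weight $O(k^2n^{-\gamma_m})=O(b_1)$. By (6), the other paths have weight at most a constant times
$$k^2(J/n)^{\gamma_m}\sum_{J\le j<2J}\ \sum_{l\ne m}H_j(m,l)P_j(l,mj+q).$$
Markov's inequality gives $P_j(l,mj+q)\lesssim(1+l^{\nu_0})y_J^{\nu_0}$. So the terms with $|l-m|\ge3$ contribute $O(J^{-2}y_J^{\nu_0})$ to the double sum.

Let $|l-m|\in\{1,2\}$. Prolong $(m_j=l,\dots,m_1)$ to length $2J$ by repeating the initial value $l$. Its probability changes by a bounded factor. Its area becomes $q+2lJ+(m-l)j$, which determines $j$. Prolongation is therefore injective, and
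$$\sum_{J\le j<2J}P_j(l,mj+q)\lesssim P\big(|A-q|\le CJ\mid m_{2J}=l\big)\lesssim y_J^{\nu_0}.\tag{7}$$
With Lemma 2 this proves the first claim. It also shows that first jumps of size at least two have weight $O(b_J/J)$.

Suppose the first jump has size one and the path is not $R$-regular. Then the prolonged chain has at least $R$ jumps, or has a jump of size at least two, or is nonzero at index $\lceil J/R\rceil$. Let $\varepsilon'$ be the probability of this event.

As $J\to\infty$, the waiting times between indices $2J$ and $J/R$ have sum tending to $a\log2R$ and maximum tending to 0, in probability. So $\limsup_J\varepsilon'$ is at most the probability that $S$ makes at least $R$ jumps or survives until time $a\log R$. This tends to 0 as $R\to\infty$. For these paths the bound in (7) becomes $\min(\varepsilon',y_J^{\nu_0})\le(\varepsilon')^{1-\nu/\nu_0}y_J^\nu$. ∎

A *shape* is a sequence $m=l_0,l_1,\dots,l_r=0$ of nonnegative integers with steps $\sigma_i=l_i-l_{i-1}=\pm1$ and positive intermediate terms. A path of this shape is specified by its jump indices $n=j_0>j_1>\dots>j_r\ge1$. Its area is $mn+\sum_{i\ge1}\sigma_ij_i$.

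Let $g_j$ have the same argument as $\alpha_j$, with $|g_j|^2=-(j/a)\log(1-|\alpha_j|^2)$. These are independent standard complex Gaussians. Put
$$g_\pi=\prod_{\sigma_i=-1}g_{j_i}\prod_{\sigma_i=1}\bar g_{j_i}.$$

**Lemma 4.** For a fixed shape,
$$E|Y_\pi|^2\asymp\prod_{i=1}^r\frac1{j_i}\Big(\frac{j_i}{j_{i-1}}\Big)^{\gamma_{l_{i-1}}}.\tag{8}$$
As $j_r\to\infty$, uniformly in the other indices, the ratio of the two sides converges and $Y_\pi/\|Y_\pi\|_2=\pm g_\pi+o_{L^2}(1)$. The sign depends only on the shape. The errors for different paths are orthogonal.

*Proof.* The statements about (8) follow from (6) and $E|\alpha_j|^2=a/(j+a)$.

The correlation of $Y_\pi$ with $g_\pi$ factorises over $j$. A step that stays at height 0 contributes 1. A step that stays at height $l\ge1$ contributes $1-O(j^{-2})$, because $u_{l,l}=1+O(|\alpha|^2)$. A jump contributes $\pm1+o(1)$, because
$$u_{l,l-1}=l\alpha+O(|\alpha|^3),\qquad u_{l,l+1}=-l\bar\alpha+O(|\alpha|^3),\qquad\|\sqrt{j/a}\,\alpha_j-g_j\|_2\to0.$$
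Finally, $g_\pi$ has the same rotation character as $Y_\pi$. ∎

**Proposition 5.** Fix $K\ge1$. For $k\le Kn$ and large $n$, $V_n(k)\asymp v_n(k)$. For fixed $m$, $\sum_{J\le n}b_J\lesssim v_n(k)$. If $k$ is generic, then $b_J=o(v_n(k))$ for each fixed $J$.

*Proof.* All sums over $J$ are dyadic. We first check the claims about $b_J$.

- If $m=0$, then $\sum b_J\lesssim k$, and $b_J\lesssim k^{2-\nu}$ for fixed $J$.
- If $\gamma_m>1$ or $|q|\ge n/2$, then $b_J\lesssim(k^2/n)(J/n)^c$ for some $c>0$.
- Otherwise $m\ge1$, $\gamma_m\le1$ and $k\asymp n$. Summing separately over $J\le|q|$ and $J>|q|$ bounds $\sum b_J$ by a constant times the $m$-th term of $v_n(k)$. For fixed $J$ we have $b_J\lesssim n^{2-\gamma_m}(1+|q|)^{-\nu}$. This is $o(v_n(k))$ if $|q|\to\infty$, and also if $q$ is bounded and $\gamma_m=1$.

Lemma 3 and (5), with $M\ge2K$, now give $V_n(k)\lesssim v_n(k)$.

For the lower bound we count paths, using (8).

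- For $k\le n/4$, take the shape $(0,1,0)$ with $k\le j_2\le2k$. These paths have total weight of order $k$.
- For $n/4\le k\le Kn$, take the shape $(m,m-1,\dots,0)$ with $m=\lceil2K\rceil$. At least $cn^{m-1}$ such paths have area $k$ and all $j_i\ge n/4$. Their total weight is at least a constant times $n$.
- For $m\ge1$ with $\gamma_m\le1$, and $C(1+|q|)\le J\le n/2$, take the shape $(m,m+1,m,\dots,0)$. Choose $j_2>\dots>j_{m+2}$ freely in $\frac J{m+1}[\frac54,\frac74]$. The area constraint then determines $j_1\in[J,2J)$. This gives weight at least $cn^{2-\gamma_m}J^{\gamma_m-1}$ at scale $J$.

Summing the last bound over $J$ gives the $m$-th term of $v_n(k)$ when $|q|\le c'n$. When $|q|>c'n$, that term is $O(\min(k,n))$. ∎

## 4. Generic powers of size $O(n)$

**Proposition 6.** For distinct generic sequences with $k\le Kn$, the variables $p_k/\sqrt{V_n(k)}$ converge to independent standard complex Gaussians. They are asymptotically independent of any fixed function of $(\omega,\alpha_1,\alpha_2,\dots)$.

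*Proof.* Fix $\eta>0$. Discard from (3) the paths with $m_n\ge M$, the paths of scale below $J_n$, and the paths that are not $R$-regular. By (5), Proposition 5 and Lemma 3, we can choose $M$, $R$ and a slowly growing $J_n\to\infty$ so that the discarded weight is at most $\eta V_n(k)$ for large $n$.

In the remaining terms replace $Y_\pi$ by $\pm\|Y_\pi\|_2g_\pi$. By Lemma 4 the error has variance $o(V_n(k))$. We have now approximated $p_k/\sqrt{V_n(k)}$ by finitely many Gaussian forms, one for each shape.

Consider the kernel of a shape with $r\ge2$ jumps, restricted to scale $J$. It is supported on
$$J/R\le j_i<2J,\qquad\sum\sigma_ij_i=q.$$
If this set is nonempty, then $y_J\gtrsim1$. By (8), the squared entries are then at most a constant times $J^{1-r}b_J/V_n(k)\lesssim J^{1-r}$.

Split the indices into groups of sizes $d$ and $r-d$. Because of the linear constraint, each row has $O(J^{r-d-1})$ nonzero entries and each column has $O(J^{d-1})$. Schur's test bounds the operator norm by
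$$CJ^{(1-r)/2}J^{(r-2)/2}=CJ^{-1/2}.$$
The sum over dyadic $J\ge J_n$ tends to 0, so Fact B applies.

The forms involve only the $\alpha_j$ with $j\ge J_n/R$. They are therefore asymptotically independent of any fixed function of $(\omega,\alpha_1,\dots)$. Let $\eta\to0$. The limiting covariances are those of the normalised traces. ∎

## 5. Resonant powers

Let $\mathcal F_n=\sigma(\omega,\alpha_1,\dots,\alpha_{n-1})$. Then $L_n$ is a martingale, and its $k$-th coefficient is the sum of the $Y_\pi$ with area $k$ and $m_n=0$. By (5) and Fact A, the martingale convergence theorem gives
$$p_k\to\sqrt{ak}\,\xi_k,\qquad h_n(z):=2\operatorname{Im}L_n(z)\to h(z)\qquad\text{in }L^2,\tag{9}$$
for fixed $k$ and $|z|<1$. Here the $\xi_k$ are independent standard complex Gaussians on our probability space. They are independent of ω, because $L_n$ is a function of the variables $\bar\omega\alpha_j$.

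Fix $m\ge1$ with $\gamma=\gamma_m<1$. On the unit circle, $B_n=\omega z^ne^{ih_n}$. Rotation invariance and the Chu–Vandermonde identity give
$$C_n:=Ee^{imh_n(1)}=\prod_{j<n}E\Big(\frac{1+\alpha_j}{1+\bar\alpha_j}\Big)^m=\prod_{j<n}\prod_{l=1}^m\frac{j-a(l-1)}{j+al}\sim\kappa_mn^{-am^2}.$$
Put $Z_n(q)=C_n^{-1}\int e^{-iq\theta}e^{imh_n(e^{i\theta})}$. For $k=mn+q$, the paths with $m_n=m$ contribute exactly
$$\frac km\,C_n\,\omega^mZ_n(q)\tag{10}$$
to $p_k$.

**Proposition 7.** We have $Z_n(q)=E[\mu_m(q)\mid\mathcal F_n]$. Hence $Z_n(q)\to\mu_m(q)$ in $L^2$.

*Proof.* Fix $n$ and let $|z|=r<1$. By rotation invariance, the conditional law of $h(z)-h_n(z)$ given $\mathcal F_n$ is that of
$$-2\sum_{j\ge n}\arg(1+\bar\alpha_j\rho_j),\qquad\rho_{j+1}=r|\varphi_{\alpha_j}(\rho_j)|,\quad\rho_n=|B_n(z)|.$$
Let $G_r(\rho)$ be the characteristic function of this series at $m$, when $\rho_n=\rho$.

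Run the recursion from $\rho,\rho'\in[0,1]$ with the same $\alpha_j$. Then
$$|\rho_{j+1}-\rho'_{j+1}|\le r|\rho_j-\rho_j'|\,\frac{1-|\alpha_j|^2}{|1+\bar\alpha_j\rho_j||1+\bar\alpha_j\rho'_j|}.$$
By Cauchy–Schwarz and angular averaging, the fraction has conditional second moment at most
$$E\frac{1+|\alpha_j|^2}{1-|\alpha_j|^2}=\frac{j+a}{j-a}.$$
Here $a<1/2$, since $\gamma<1$. It follows that $E|\rho_j-\rho_j'|^2\lesssim|\rho-\rho'|^2r^{2(j-n)}j^{2a}$.

The differences of the summands are martingale differences. Expanding the logarithm bounds their second moments by $Cj^{-1}E|\rho_j-\rho'_j|^2$. So the series converges for every starting value, and
$$|G_r(\rho)-G_r(\rho')|\lesssim|\rho-\rho'|(1-r)^{-a}.$$

Next, $E|B_n(z)|^2=\sum_kP_n(1,k)r^{2k}\ge r^{2n}$, because the chain started at 1 has mean area at most $n$. Thus $E(1-|B_n(z)|)\lesssim1-r$. Uniformly in $\arg z$, we obtain
$$E[e^{imh(z)}\mid\mathcal F_n]=G_r(1)e^{imh_n(z)}+O_{L^1}\big((1-r)^{1-a}\big).$$
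The error is $o((1-r)^{am^2})$, since $a+am^2\le\gamma<1$.

Taking expectations and using $Ee^{imh(z)}=(1-r^2)^{am^2}$ shows that $G_r(1)(1-r^2)^{-am^2}\to1/C_n$. Now divide the last display by $(1-r^2)^{am^2}$, integrate against $e^{-iq\theta}$, and let $r\uparrow1$. ∎

Let $q=o(n)$. By Lemma 3 and (5), the paths with $m_n\ne m$ have weight $O_M(n)+O(V_n(k)/M)$ for every large $M$. Proposition 5 gives $V_n(k)/n\to\infty$, so this weight is $o(V_n(k))$. For fixed $q$, (10) and Proposition 7 therefore give
$$n^{am^2-1}p_{mn+q}\to\kappa_m\omega^m\mu_m(q)\qquad\text{in }L^2.\tag{11}$$

**Proof of Theorem 2(3).** For $N>n$, separate the paths of length $N$ that have no jump at an index $\ge n$. Lemma 3 and (6) give, uniformly in $q$,
$$P_N(m,mN+q)=(1+O(1/n))\frac{C_N^2}{C_n^2}P_n(m,mn+q)+O(N^{-\gamma}n^{\gamma-1}).$$
Divide by $C_N^2$ and let $N\to\infty$. This yields $E|Z_n(q)|^2=c_m(q)+O(n^{\gamma-1})$. The error is $o(c_m(q))$ when $q=o(n)$, and (10) finishes the proof. ∎

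**The resonant limits are not Gaussian.** For $x,y$ on the circle put
$$d(x,y)=|1-r^2x\bar y|=\big((1-r^2)^2+r^2|x-y|^2\big)^{1/2}.$$
This function satisfies the triangle inequality. The $2N$-th absolute moment of the regularisation of $\mu_m(q)$ is at most the integral of
$$\Big(\prod_{i<j}d(x_i,x_j)d(y_i,y_j)\Big/\prod_{i,j}d(x_i,y_j)\Big)^\gamma.$$
Removing a closest pair $(x_i,y_j)$ repeatedly bounds this integrand by a constant depending on $N$ times $\sum_{\sigma\in S_N}\prod_id(x_i,y_{\sigma(i)})^{-\gamma}$. So dominated convergence applies as $r\uparrow1$.

Choose $\gamma'\in(\gamma,1)$. Fatou's lemma, Cauchy's determinant formula and Jensen's inequality give
$$E|\mu_m(q)|^{2N}\le\Big(\int\Big|\det\frac1{x_i-y_j}\Big|^{\gamma'}\Big)^{\gamma/\gamma'}\le(C^NN!)^{\gamma/\gamma'}.$$
The last step expands the determinant and uses the subadditivity of $t^{\gamma'}$. A nonzero centred Gaussian vector has $2N$-th moments at least $c^NN!$. Since $c_m(q)>0$, the centred variable $\omega^m\mu_m(q)$ is not Gaussian. ∎

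## 6. Powers $k\gg n$

### 6.1 Two estimates

Let $N(I)$ be the number of points in an arc $I$.

**Lemma 8.** Fix $r\ge2$ and an integer $s\ge0$.

(a) $\|N(I)-n|I|/2\pi\|_r\lesssim\log^{1/2}(2+n|I|)$.

(b) If $n\delta\to0$, the expected number of pairs of distinct points within distance δ is $o(n)$.

(c) Let $n\delta\le1$, and let $I'\subset I$ be concentric arcs of radii $2\delta$ and $4\delta$. Then
$$\Big\|\sup_{\theta\in I'}\Big|\sum_{\theta_j\notin I}\partial_\theta^s\cot\frac{\theta-\theta_j}2\Big|\,\Big\|_r\lesssim\delta^{-s-1}.$$

*Proof.* (a) Let $\Delta_j$ be the increase of $\arg B_j$ along $I$. Then $|N(I)-\Delta_n/2\pi|\le1$. The process $\Delta_j-j|I|$ is a martingale with increments bounded by $2\pi|\alpha_j|$. Burkholder's inequality gives the required bound for its increment after $j_*=\min(n,\lceil1/|I|\rceil)$.

The process $\lfloor\Delta_j/2\pi\rfloor$ is nondecreasing, since $\varphi_\alpha$ is an orientation-preserving homeomorphism of the circle. It has bounded jumps. Its conditional expected increase up to time $j_*$ is bounded, by the martingale property. Garsia's lemma for increasing processes then bounds all moments of $\Delta_{j_*}$.

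(b) This follows from Fact C, rotation invariance, and the uniform integrability supplied by (a).

(c) The mean density contributes $O(n\delta^{-s})$; for $s=0$ use that the cotangent is odd. For the remainder, integrate by parts and use (a). The resulting bound is a constant times
$$\delta^{-s-1}+\int_{4\delta}^\pi t^{-s-2}\log^{1/2}(2+nt)\,dt\lesssim\delta^{-s-1}.\qquad∎$$

**Lemma 9.** There is $m_*$ such that, uniformly in $m\ge m_*$, $n$, $k$ and $d$,
$$|P_n(m,k+d)-P_n(m,k)|\lesssim m^8n^{-3/2}|d|^{1/2}.$$

*Proof.* By Fourier inversion, it suffices to prove that the chain started at $m_n=m$ satisfies $|Ee^{itA}|\lesssim m^8(n|t|)^{-3/2}$ for $0<|t|\le\pi$. Put $L=n|t|$ and $\eta=m^2L^{-3/8}$. The claimed bound is $C\eta^4$, so we may assume that η is small.

Let $n_0=\lceil nL^{-1/8}\rceil$ and $b=\lceil nL^{-1/2}\rceil$. Divide the steps $n_0\le j<n$ into consecutive blocks of length between $b$ and $2b$. Call a block *simple* if the chain jumps exactly once in it, by one, between heights in $[1,2m]$.

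Condition on everything except the positions of the jumps inside the simple blocks. These positions are then independent. By (6), each is uniform up to a relative error $O(m^2b/n_0)=O(\eta)$. Moving a jump by one step changes $A$ by $\pm1$. So each simple block contributes a factor $O(\eta+1/(b|t|))=O(\eta)$ to the conditional characteristic function. It remains to show that, outside an event of probability $O(\eta^4)$, there are at least four simple blocks.

Realise the chain through $S$. The blocks have total duration of mean at least $\frac a8\log L-O(1)$ and variance $O(n_0^{-2})=O(L^{-7/4})$. If $m_*\ge20$ is large enough, $S$ therefore makes ten jumps during the blocks with probability $1-O(L^{-3/2})$.

Let $T$ be the longest duration of a block. A sum of independent exponentials has centred fourth moment at most nine times its squared variance. The variances of the block durations sum to $O(n_0^{-2})$, so $\|T\|_4\lesssim b/n_0$.

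Given the $\tau_j$ and the past of $S$, each of the first ten jumps is followed by another in the same block with probability at most $8m^2T$. Four such coincidences therefore have probability $O(\eta^4)$. If there are at most three, then at least four of the ten jumps are alone in their blocks. Those blocks are simple. ∎

### 6.2 The variance

**Proposition 10.** If $x=k/n\to\infty$, then $V_n(k)/n\to1$.

*Proof.* Put $U(k)=V_n(k)/n$ and $D=\lceil nx^{-36}\rceil$.

*Step 1: $U$ is nearly constant on $k'=k+d$, $|d|<D$.* Use the first sum in (4) at $k'$. The terms with $m<m_*$ contribute $O(x^{1-\nu})$, by Lemma 3. The terms with $m>x^2$ contribute $O((U(k')+1)/x)$, by the second identity in (4). Thus
$$U(k')=(1+o(1))\,k\sum_{m_*\le m\le x^2}\frac{P_n(m,k')}m+o(1).$$
By Lemma 9, replacing $k'$ by $k$ in $P_n$ changes the right side by $O(x\cdot x^{16}\cdot x^{-18})$. Hence, uniformly for $|d|<D$,
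$$U(k+d)=(1+o(1))U(k)+o(1).\tag{12}$$

*Step 2: an average of $U$ tends to 1.* Let ψ be the Fejér kernel with frequencies $|d|<D$, normalised by $\|\psi\|_2=1$. Then $\|\psi\|_1^2\lesssim1/D$, and
$$\sum_d|\hat\psi(d)|^2V_n(k+d)=E|X(e^{ik\theta}\psi)|^2.\tag{13}$$

Let $\delta=2\pi/\lceil n\sqrt x\rceil$. Take a smooth partition of unity $(\chi_b)$, where $\chi_b$ is nonnegative, is supported within δ of $b\delta$, and has $s$-th derivative $O(\delta^{-s})$. Put
$$X_b=X(e^{ik\theta}\psi\chi_b),\qquad G_b=\max_{s\le80}\ \delta^s\sup_{\operatorname{supp}\chi_b}|\psi^{(s)}|.$$
Bound each supremum by a local average plus the integral of the derivative. Since $D\delta\lesssim1$, Bernstein's inequality gives $\sum_bG_b\lesssim\|\psi\|_1/\delta$.

Expand (13) as $\sum_{b,b'}EX_b\bar X_{b'}$. First take the pairs whose centres are less than $4\delta$ apart. The terms involving the same particle twice sum to $n$. The other terms sum in absolute value to at most
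$$E\sum_{i\ne j,\ |\theta_i-\theta_j|\le6\delta}|\psi(\theta_i)|^2=o(n),$$
by rotation invariance and Lemma 8(b).

Now let the centres be at least $4\delta$ apart. Choose a smooth $v$ equal to 1 on $\operatorname{supp}\chi_b$, supported within $2\delta$ of $b\delta$, with $v^{(s)}=O(\delta^{-s})$. Put $\mathcal D=\sum_iv(\theta_i)\partial_i$. Integration by parts gives $E\mathcal DF=-E\Lambda F$, where
$$\Lambda=X(v')+\frac\beta2\sum_{i<j}(v(\theta_i)-v(\theta_j))\cot\frac{\theta_i-\theta_j}2.$$
The function Λ is smooth, and $\|\mathcal D^s\Lambda\|_r\lesssim\delta^{-s-1}$ for fixed $r,s$. To see this, let $I$ be the arc of radius $4\delta$ about $b\delta$. The term $X(v')$ and the pairs inside $I$ contribute $O(\delta^{-s-1}N(I)^2)$. Lemma 8(c) handles the pairs with one point outside $I$.

For smooth $f$ supported in $\operatorname{supp}\chi_b$, and smooth $F$,
$$-ik\,E[X(e^{ik\theta}f)F]=E[X(e^{ik\theta}f')F]+E[X(e^{ik\theta}f)(\mathcal D+\Lambda)F].$$
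Apply this 80 times, starting from $f=\psi\chi_b$ and $F=\bar X_{b'}$. Since $\mathcal D\bar X_{b'}=0$, Hölder's inequality gives
$$|EX_b\bar X_{b'}|\lesssim(k\delta)^{-80}G_bG_{b'}.$$
These pairs contribute $O(x^{-40}\delta^{-2}/D)=O(nx^{-3})$ in total. So (13) equals $n+o(n)$, and (12) completes the proof. ∎

This proves Theorem 2(2). Together with Proposition 5, it also proves the uniform estimate $V_n(k)\asymp v_n(k)$.

### 6.3 Gaussian limit and independence

**Proposition 11.** Let $f=f_n$ be real and continuous, with Fourier support in $|k|\ge n\ell_n$, where $\ell_n\to\infty$. Let $g=g_n$ be real and smooth. Suppose that
$$n\|f\|_2^2\to\sigma^2,\qquad\|f\|_\infty^2\sup_kV_n(k)=o(n),\qquad\|g'\|_2^2=O(n).$$
Then $Ee^{iX(f+g)}-e^{-\sigma^2/2}Ee^{iX(g)}\to0$.

*Proof.* The hypotheses imply $\|f\|_\infty\to0$. Divide the circle into equal cells of length δ, with $n\delta\to0$ and $n\ell_n\delta\to\infty$. Write $[F]$ for the function obtained by averaging $F$ over each cell. The mean-zero primitive $F$ of $f$ satisfies $\|F\|_2\le\|f\|_2/(n\ell_n)$. Bounding $F^2$ at the cell endpoints gives
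$$\|[f]\|_2^2\lesssim\delta^{-2}\big(\|F\|_2^2+\delta\|F\|_2\|f\|_2\big)=o(1/n).\tag{14}$$

*Good particles.* Let $z_i$ be the centre of the cell containing $\theta_i$, and let $d_{ij}$ be the distance from $z_i$ to $z_j$. Call $i$ *good* if
$$\sum_{j\ne i}\frac{\delta^2}{d_{ij}^2}\le\varepsilon,\qquad\delta\Big|\sum_{j\ne i}\cot\frac{z_i-z_j}2\Big|\le\varepsilon.$$
Cover the circle by $O(n)$ arcs of radius $2/n$ and apply Lemma 8. This shows that
$$n^{-1}\sum_{j\ne1}\cot\frac{\theta_1-\theta_j}2\qquad\text{and}\qquad n^{-2}\sum_{j\ne1}\operatorname{dist}(\theta_1,\theta_j)^{-2}$$
are tight. Since $n\delta\to0$, we can let $\varepsilon\to0$ so slowly that $P(1\text{ is good})\to1$. By invariance under rotation by δ, this event is independent of $z_1$.

Let $E_i$ denote conditional expectation given $z_i$ and all the other particles. For good $i$, the conditional density of $\theta_i$ is $1+O(\varepsilon)$ times the uniform density on its cell. Moving $\theta_j$ within its own cell changes this density by a factor $1+O(\delta^2/d_{ij}^2)$.

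Put
$$s_i^2=[f^2](\theta_i),\qquad W_i=1_{\{i\text{ good}\}}\big(f(\theta_i)-E_if(\theta_i)\big),\qquad W=\sum_iW_i,\qquad\Sigma=\sum_iE_iW_i^2.$$
By (14) and the preceding remarks, $E|\Sigma-\sum_is_i^2|\to0$. The sum $\sum_is_i^2=X([f^2])$ has mean $n\|f\|_2^2$. Its variance is at most $\sup_kV_n(k)\,\|f\|_\infty^2\|f\|_2^2\to0$. Hence $\Sigma\to\sigma^2$ in $L^1$.

*$W$ approximates $X(f)$.* Since $E_iW_i=0$, we have $E[WX(f)]=E\Sigma\to\sigma^2$. For $i\ne j$, moving $\theta_i$ within its cell changes $W_j$ by $O(s_j\delta^2/d_{ij}^2)$. Therefore
$$\sum_{i\ne j}|EW_iW_j|\lesssim E\sum_{i\ne j\text{ good}}s_is_j\frac{\delta^2}{d_{ij}^2}\le\varepsilon E\sum_is_i^2\to0.$$
Thus $EW^2\to\sigma^2$. Proposition 10 gives $EX(f)^2\to\sigma^2$. The three limits together imply $\|X(f)-W\|_2\to0$.

*The characteristic function.* For $0\le t\le1$ let $Z=e^{iX(tf+g)}$ and $\phi(t)=EZ$. Then $\phi'(t)=iE[WZ]+o(1)$.

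Let $o_i$ be the oscillation of $g$ on the cell of $\theta_i$. We have $E\sum_io_i^2\le n\delta^2\|g'\|_2^2\to0$. Write
$$Z=Z_i\exp\big(i(tf(\theta_i)+g(\theta_i)-g(z_i))\big),$$
where $|Z_i|=1$ and $E_iZ_i=Z_i$. Expanding the exponential gives
$$E[W_iZ]=it\,E[Z\,E_iW_i^2]+O\big(E[\|f\|_\infty s_i^2+s_io_i]\big).$$
The errors sum to $o(1)$ by Cauchy–Schwarz. So $\phi'(t)=-t\sigma^2\phi(t)+o(1)$, uniformly on $[0,1]$. Integrate. ∎

## 7. Completion of the proofs

### Theorem 1

Pass to a subsequence along which each ratio $k/n$ is bounded or tends to infinity. For the bounded ratios, joint convergence follows from (9), (11) and Proposition 6.

Take any real linear combination of the real and imaginary parts of all the normalised traces. Write it as $X(g)+X(f)$, where $g$ contains the frequencies $O(n)$ and $f$ the others. Since $V_n(k)\gtrsim\min(k,n)$, we have $\|g'\|_2^2=O(n)$. Also $\|f\|_\infty^2=O(1/n)$ and $\sup_kV_n(k)=o(n^2)$. Propositions 10 and 11 and the Cramér–Wold device give the stated joint limit. Non-Gaussianity was proved in Section 5. ∎

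### Theorem 2(1)

Fix $K$. Let $n/K\le k\le Kn$, with $|k-mn|\ge n/K$ whenever $\gamma_m\le1$. For each fixed $m$ we then have $b_J\lesssim n(J/n)^c$ with $c>0$. So the scales below $\varepsilon n$ have weight $O(\varepsilon^cn)$.

By (5) and Lemmas 3 and 4, for each $\eta>0$ there are $\varepsilon>0$ and finitely many shapes such that
$$\Big\|p_k-k\sum_{\text{shapes}}n^{-r/2}\sum_{mn+\sum\sigma_ij_i=k}\Phi(j_1/n,\dots,j_r/n)\,g_\pi\Big\|_2^2\le\eta n\tag{15}$$
for large $n$, uniformly in such $k$. Here Φ depends on the shape. It is uniformly continuous on $\{1>t_1>\dots>t_r\ge\varepsilon\}$ and vanishes elsewhere.

The variance of the approximant, divided by $n$, is a finite sum of Riemann sums over slices of these simplices. They converge when $k/n\to x$; for the shape $(1,0)$, choose $\varepsilon\ne1-x$. Letting $\eta\to0$ proves that $V_n(k)/n$ converges. The limit is finite and positive by Proposition 5. ∎

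### Theorem 3

Since $\beta<4$, we have $V_n(k)\asymp\min(k,n)$.

*Decomposition.* Pass to a subsequence along which the measures $\sum_{k\ge1}\min(k,n)|\hat f_n(k)|^2\delta_{k/n}$ converge on $[0,\infty]$. Choose $\ell_n\to\infty$ so slowly that the upper limit of their mass on $[1/\ell_n,2/K]\cup[K,2\ell_n]$ tends to 0 as $K\to\infty$.

Let $\Pi_N$ be the Fourier multiplier $\chi(k/N)$, where χ is smooth and even, equals 1 on $[-1,1]$, and vanishes outside $[-2,2]$. Put
$$f^{\rm lo}=\Pi_{n/\ell_n}f_n,\qquad f^{\rm mid}=(\Pi_{Kn}-\Pi_{n/K})f_n,\qquad f^{\rm hi}=f_n-\Pi_{n\ell_n}f_n.$$
The linear statistic of the remainder has variance tending to 0 as $n\to\infty$ and then $K\to\infty$. It therefore suffices to show, for fixed $K$, that the three pieces give asymptotically independent Gaussians with their respective variances.

The oscillation hypothesis gives $\|f_n-\Pi_Nf_n\|_\infty\to0$ uniformly for $N\ge n/K$. Hence $\|f^{\rm mid}\|_\infty\to0$ and $\|f^{\rm hi}\|_\infty\to0$.

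*High frequencies.* Along a further subsequence, Proposition 11 applies with $f=f^{\rm hi}$ and $g=f^{\rm lo}+f^{\rm mid}$.

*Low frequencies.* By Fact A, $X(f^{\rm lo})$ is asymptotically Gaussian. By (5) and Lemma 3, up to $o(1)$ in $L^2$ it involves only paths with $m_n=0$ and scale at most $n/\sqrt{\ell_n}$. These paths depend only on ω and on the $\alpha_j$ with $j\le2n/\sqrt{\ell_n}$.

*Middle frequencies.* Insert (15), with $2K$ in place of $K$, into $\sum_{k>0}\hat f^{\rm mid}(k)p_k$. The errors for different $k$ are orthogonal, so the total error has variance $O(\eta)$. The resulting forms involve only $j\ge\varepsilon n$. For large $n$ they are independent of the low-frequency approximation.

Divide $[\varepsilon,1]^r$ into small cubes. Replace Φ by a step function that is constant on each cube inside the simplex and zero on the other cubes. If the cubes are small enough, (15) still holds with $4\eta$ in place of η. Indeed, the slices are transversal to the diagonals $t_i=t_{i+1}$, except for the shape $(0,1,0)$. For that shape the slices satisfy $t_1-t_2\ge1/K$ and avoid the diagonal.

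On each cube the kernel is a constant times
$$n^{-r/2}\,\hat\psi\Big(mn+\sum_i\sigma_ij_i\Big),\qquad\psi=-i(f^{\rm mid})'.$$
Split the indices into nonempty groups of sizes $d$ and $r-d$. The resulting matrix is obtained from a submatrix of $(\hat\psi(x+y))_{x,y\in\mathbb Z}$ by repeating each row at most $n^{d-1}$ times and each column at most $n^{r-d-1}$ times. The matrix $(\hat\psi(x+y))$ has norm $\|\psi\|_\infty$. By Bernstein's inequality, the kernel therefore has operator norm at most
$$Cn^{-1}\|\psi\|_\infty\lesssim\|f^{\rm mid}\|_\infty\to0.$$
Fact B applies. Let $\eta\to0$, and then $K\to\infty$. ∎
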